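\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gs}{\sigma}
\newcommand{\tr}{{\mathtt T}}

\begin{document}

\title[Coupling sensitivity of chaos]{Lyapunov exponents for weakly coupled expanding maps: Daido's logarithmic law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ expanding maps of the interval or of the circle that share the same Lyapunov exponent $\chi$ and interact through a deterministic coupling of strength $\gep$. Daido predicted in 1984 that such a coupling splits the exponents by an amount of order $1/\log(1/\gep)$. We prove this prediction and identify the constants. For two copies of one map the exponents are $\chi\pm\gs^2/(2\log(1/\gep))+O(1/\log^2\gep)$, where $\gs^2$ is the asymptotic variance of the expansion rate. For any strongly connected network the leading correction to the whole spectrum is given by an optimal switching problem for Brownian motions. We solve this problem for the one-way ring, whose exponents turn out to be asymptotically equally spaced. No noise is added and no sign condition is imposed on the coupling.

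\bigskip
\noindent\emph{AMS subject classification (2020 MSC)}: 37D20, 37H15, 37L60, 60K37, 82B44
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background}
One of the simplest models of interacting chaotic systems is the map of the unit square
\begin{equation}\label{eq:two}
(x_1,x_2)\,\mapsto\,\big((1-\gep)f(x_1)+\gep f(x_2),\ (1-\gep)f(x_2)+\gep f(x_1)\big),
\end{equation}
where $f$ is a chaotic map of $[0,1]$. At $\gep=0$ its Lyapunov exponents $\lambda_1\ge\lambda_2$ both equal the exponent $\chi$ of $f$. On numerical and heuristic grounds, H.~Daido \cite{Da1,Da2} claimed that
\begin{equation}\label{eq:Daido}
\lambda_{1,2}(\gep)-\chi\ \stackrel{\gep\searrow0}{\sim}\ \pm\frac{C}{\log(1/\gep)}\,.
\end{equation}
He named this effect \emph{coupling sensitivity of chaos} and proposed it as a universal property of systems with fluctuating expansion rates. It is now textbook material in physics \cite{PP}. Replacing the chaotic signal with white noise, Zillmer, Ahlers and Pikovsky \cite{ZAP,AZP} predicted the value of $C$, as well as an avoided crossing of the exponents when the two maps differ slightly. For lattices of maps the same order of magnitude was found by simulations and approximate arguments \cite{LPR,CP}.

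To our knowledge \eqref{eq:Daido} has not been proven for any deterministic system. What is understood rigorously is a related problem for IID matrices. Giacomin and Greenblatt \cite{GG}, starting from a two-scale idea of Derrida and Hilhorst \cite{DH}, obtained a singularity of the form \eqref{eq:Daido} for the transfer matrices of the Ising chain in a centered random field. These are positive two by two matrices, and the disorder has a H\"older density. The derivatives of a coupled system along an orbit are instead dependent, have entries of both signs, and are sampled from a measure that changes with $\gep$. We show that the approach of \cite{GG} can nevertheless be carried over to this setting, for any number of maps.

\subsection{The main results}
Let $N\ge2$ and $Q:=[0,1]^N$. Each $f_i$, $i=1,\dots,N$, is a \emph{full branch expanding map}: $[0,1]$ is cut into finitely many intervals, and on the closure of each of them $f_i$ extends to a $C^2$ diffeomorphism onto $[0,1]$ with $|f_i'|>1$. Skew tent maps, skew Bernoulli maps and all $C^2$ expanding circle maps are of this type. Let $\mu_i$ be the absolutely continuous invariant probability of $f_i$ and set
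\[
\chi_i:=\int\log|f_i'|\dd\mu_i\,,\qquad
\gs_i^2:=\lim_{t\to\infty}\frac1t\,\mathrm{Var}_{\mu_i}\big(\log|(f_i^t)'|\big)\,.
\]
From now on $f:=f_1\times\dots\times f_N$ and $\mu:=\mu_1\times\dots\times\mu_N$. The inverse branches of $f$ are denoted by $\psi_\go$, and the sets $\psi_\go(Q)$ are called cells. The coupled system is
\[
F\,:=\,f+\gep g\,,\qquad\text{and we set}\quad k:=\log(1/\gep)\,.
\]
Here $g:Q\to\bbR^N$ is $C^2$ up to the boundary on each cell, and we are in one of two cases:
\begin{enumerate}[label=(\alph*)]
\item $F(Q)\subset Q$, as in \eqref{eq:two};
\item $f$ and $g$ are $C^2$ on the torus and $F$ is taken modulo one.
\end{enumerate}
For small $\gep$ the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_N$ of $F$ exist and are the same at Lebesgue almost every point (Lemma~\ref{th:acip}).

The \emph{coupling graph} has an edge $i\to j$ if $i\ne j$ and $\partial_jg_i\not\equiv0$. We call this edge \emph{removable} if there is a continuous $u:Q\to\bbR$ such that, in the interior of each cell,
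\begin{equation}\label{eq:remov}
\partial_jg_i(x)\,=\,f_i'(x_i)\,u(x)-f_j'(x_j)\,u(f(x))\,.
\end{equation}
We assume:
\begin{enumerate}[label=(H\arabic*)]
\item $\gs_i>0$ for every $i$;
\item the coupling graph is strongly connected and has no removable edge;
\item with $\chi:=\frac1N\sum_i\chi_i$, each $\delta_i:=k(\chi_i-\chi)$ has a finite limit as $\gep\searrow0$.
\end{enumerate}
For fixed maps (H3) just says that $\chi_1=\dots=\chi_N$. In order to include a small mismatch, we let $\psi_\go$ and $g\circ\psi_\go$ depend on $\gep$, provided that they converge in $C^2$ to data of the same type and that the coupling graph does not change. In that case (H1) and (H2) refer to the limit.

\begin{theorem}\label{th:two}
Let $N=2$ and $\Delta:=\chi_1-\chi_2$. For $\gep\searrow0$
\[
\lambda_{1,2}\,=\,\chi\pm\frac\Delta2\coth\Big(\frac{2k\Delta}{\gs_1^2+\gs_2^2}\Big)+O(k^{-2})\,,
\]
with the expression extended by continuity to $\Delta=0$. In particular, for two copies of one map with variance $\gs^2$,
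\[
\lambda_{1,2}\,=\,\chi\pm\frac{\gs^2}{2\log(1/\gep)}+O\Big(\frac1{\log^2(1/\gep)}\Big)\,.
\]
\end{theorem}

For general $N$ the constants come from a variational problem. Fix $m\in\{1,\dots,N\}$ and let $\cS$ be the set of the subsets of $\{1,\dots,N\}$ with $m$ elements. Write $I\to J$, and call this a \emph{move}, if $J$ is obtained from $I$ by replacing some $i\in I$ with some $j\notin I$ such that $i\to j$. Let $d(I,J)$ be the minimal number of moves that lead from $I$ to $J$. It is finite, as one sees by shifting elements along directed paths, and we set $d_*:=\max d$.

Let $B_1,\dots,B_N$ be independent Brownian motions whose variances and drifts are the limits of $\gs_i^2$ and $\delta_i$, and let $B_I:=\sum_{i\in I}B_i$. Fix $J_0\in\cS$ and set
\begin{equation}\label{eq:LT}
L_T\,:=\,\sup\Big\{\sum_{a=0}^K\big(B_{I_a}(t_{a+1})-B_{I_a}(t_a)\big)-K\Big\}\,,\qquad A_m\,:=\,\lim_{T\to\infty}\frac{\bbE L_T}T\,.
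\end{equation}
The supremum is over all \emph{strategies}, that is, over $K\ge0$, moves $J_0=I_0\to\dots\to I_K=J_0$ and times $0=t_0\le t_1\le\dots\le t_{K+1}=T$. The function $\bbE L_T$ is finite (Lemma~\ref{th:CLT}) and superadditive, and $\bbE L_T+2d_*$ is subadditive. So $A_m$ is well defined, and it does not depend on $J_0$.

\begin{theorem}\label{th:main}
For every $N$ and $m$, as $\gep\searrow0$,
\[
\lambda_1+\dots+\lambda_m\,=\,m\chi+\frac{A_m+o(1)}{\log(1/\gep)}\,.
\]
\end{theorem}

If the $\chi_i$ coincide and $m<N$, then $\bbE L_T\ge\bbE\max_IB_I(T)-2d_*$ is positive for large $T$, so $A_m>0$. For identical maps $A_m/\gs^2$ depends only on the coupling graph, by Brownian scaling. This gives a precise meaning to the universality proposed by Daido. We can compute all the constants for one family of graphs.

\begin{theorem}\label{th:ring}
For $N$ copies of one map whose coupling graph is a directed cycle, $A_m=\gs^2m(N-m)/N$. Therefore
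\[
\lambda_j\,=\,\chi+\frac{N+1-2j}N\,\frac{\gs^2}{\log(1/\gep)}+o\Big(\frac1{\log(1/\gep)}\Big)\,,\qquad j=1,\dots,N\,.
\]
\end{theorem}

\begin{rem}\label{rem:examples}
The hypotheses are easy to check when the (limit) maps are identical. Choose $\psi_\go$ with the same branch in all coordinates. The right-hand side of \eqref{eq:remov} vanishes at the fixed point of $\psi_\go$, so the edge is not removable if $\partial_jg_i\ne0$ there. For the diffusive coupling $g_i=\sum_jc_{ij}(f_j(x_j)-f_i(x_i))$ with $c_{ij}\ge0$, (H2) is thus just irreducibility of $(c_{ij})$. Hence \eqref{eq:Daido} holds for \eqref{eq:two}, with $C=\gs^2/2$, for every full branch expanding map with $\gs>0$. For the skew tent and skew Bernoulli maps with break point $p\neq1/2$ we have $\gs^2=p(1-p)\log^2(p/(1-p))$.

Some condition like (H2) is needed: if $F$ is smoothly conjugate to $f$, the exponents do not move.
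\end{rem}

\begin{rem}
Take $f_i(x)=2x+\frac1{10}\sin2\pi x$ on the circle and $g_1=-g_2=\sin2\pi(x_2-x_1)$. This is a real analytic family of expanding maps of the torus. By Theorem~\ref{th:two} its Lyapunov exponents are not H\"older continuous in the parameter.
\end{rem}

\subsection{A first look at the proof: two scales and one step}
The scheme we borrow from \cite{GG} is the following. In logarithmic coordinates the direction of a vector performs an almost free, centered walk in a region of size $k$. The coupling is felt only within a bounded distance from the boundary, where the motion reduces to a critical affine recursion. One glues these two descriptions into an explicit ansatz, estimates the error it makes in a single step, and uses a diffusive estimate in place of the missing contraction.

In \cite{GG} the ansatz is a probability measure. Its construction requires sharp information on the invariant measure of the affine recursion, which is not available here. We therefore glue \emph{test functions}, chosen to be insensitive to the coordinate on which the boundary acts. For two maps a single explicit function gives Theorem~\ref{th:two}. For larger $N$ the region is a polytope and we use maxima of affine functions, which also take care of its corners.

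The main difficulty comes from the signs. Cancellations could make the process stick to the boundary instead of being reflected, and this is what a removable edge allows. The central estimate, Proposition~\ref{th:layer}, says that under (H2) only a fraction $O(1/k)$ of the time is spent near the boundary. About the affine recursion we will only need to know that it cannot stay bounded.

\subsection{More on the literature, limitations and organization of the paper}

\subsubsection{Independent matrices}
The hypotheses of \cite{GG} have been weakened, and the leading constant has been identified in terms of the variance of the disorder, in \cite{Co,CGGH,DSS}. These works deal with IID two by two matrices. In \cite{DSS} two sign patterns are covered, called confined and rotating, and the mixed case is left open. The mixed case cannot be avoided on the torus, where $\partial_jg_i$ has mean zero. For $N=2$, \eqref{eq:LT} is the ground state problem of the random field Ising chain, see \cite{Co,CGH}. Bounds of order $1/\log(1/\gep)$ for positive IID matrices of larger size arise in population biology \cite{ST}.

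\subsubsection{What is not covered}
Daido's claim extends to maps with critical points, such as the logistic map, and to flows. We do not treat these: we need the invariant measure to be stable under the coupling, and for this we use uniform expansion. Our estimates are not uniform in $N$, and we have no closed formula for $A_m$ on a general graph.

\subsubsection{Organization}
In Section~\ref{sec:chain} we reduce the problem to a Markov chain and state the boundary layer estimate. Theorems~\ref{th:two} and \ref{th:main} are deduced from it in Section~\ref{sec:onestep}, and the estimate itself is proven in Section~\ref{sec:layer}. Section~\ref{sec:ring} contains the proof of Theorem~\ref{th:ring}. Throughout, $\gep$ is small and the constants $c,C>0$ do not depend on it.

\section{The underlying Markov chain}\label{sec:chain}

The following lemma is of a standard type \cite{Ke,KK}. Since we allow slopes smaller than two, we prove it in the Appendix.

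\begin{lemma}\label{th:acip}
$F$ has a unique absolutely continuous invariant probability $\mu_\gep$. It is ergodic, its Lyapunov exponents are those of Lebesgue almost every point, and $\|\mu_\gep-\mu\|_{\mathrm{TV}}=O(k\gep)$.
\end{lemma}

In particular
\begin{equation}\label{eq:sum}
\lambda_1+\dots+\lambda_N\,=\,\int\log|\det DF|\dd\mu_\gep\,=\,N\chi+O(k\gep)\,.
\end{equation}
Since $A_N=0$, this is Theorem~\ref{th:main} for $m=N$. From now on $m<N$.

\subsection{Running the dynamics backward}
Let $h$ be the density of $\mu$. Consider the stationary Markov chain with $X_0\sim\mu$ and $X_t=\psi_{\go_t}(X_{t-1})$, where from $x$ the branch $\go$ is chosen with probability $h(\psi_\go x)|\det D\psi_\go(x)|/h(x)$. Its $N$ coordinates are independent. We call $P$ its transition operator and $\cF_t$ the $\gs$-algebra generated by $X_0,\go_1,\dots,\go_t$. Derivatives of $f$ and $g$ at $X_t$ are always those of the branch $\go_t$.

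We use the classical facts that $h$ is Lipschitz and bounded below, and that for some $\theta<1$
\begin{equation}\label{eq:gap}
\|P^t\varphi-\mu(\varphi)\|_{\mathrm{Lip}}\,\le\,C\theta^t\|\varphi\|_{\mathrm{Lip}}\,.
\end{equation}
The constants depend only on expansion and distortion bounds (see e.g.\ \cite{KKM}). In particular $\chi_i$ and $\gs_i$ depend continuously on the map, and every branch is chosen with probability at least some $p_0>0$.

We make the usual martingale decomposition. With $\varphi_i:=\log|f_i'|-\chi_i$, the function $\beta_i:=\sum_{t\ge1}P^t\varphi_i$ is Lipschitz. Set
\[
z_i(t)\,:=\,\log|f_i'|(X_t)-\chi+\beta_i(X_t)-\beta_i(X_{t-1})\,.
\]
These variables are bounded. Given $\cF_{t-1}$ they are independent, with
\begin{equation}\label{eq:moments}
\bbE[z_i(t)|\cF_{t-1}]=\delta_i/k\,,\qquad\mathrm{Var}(z_i(t)|\cF_{t-1})=s_i(X_{t-1})\,,
\end{equation}
where $s_i$ is Lipschitz and $\mu(s_i)=\gs_i^2$. We write $z_I:=\sum_{i\in I}z_i$ and $\beta_I:=\sum_{i\in I}\beta_i$.

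\begin{lemma}\label{th:steer}
For every $a>0$ there is $\ell$ with the following property. For small $\gep$, for every $J\in\cS$ and every starting point, one can choose $\ell$ consecutive branches along which the sum of the $z_j$ is at least $a$ for each $j\in J$ and at most $-a$ for each $j\notin J$. The same holds for the limit maps.
\end{lemma}

\begin{proof}
By \eqref{eq:gap}, \eqref{eq:moments} and (H1) there is $\ell_0$ such that $\sum_{t\le\ell_0}(z_j(t)-\delta_j/k)$ has variance at least one from every starting point. This variable is centered and bounded by $C\ell_0$. Hence it takes a value above $c$ and a value below $-c$. Repeat such choices, separately in each coordinate. The drift contributes $O(\ell/k)$, and it is absent for the limit maps.
\end{proof}

Next we shadow $X$ by a backward orbit of $F$. Extend each coordinate of $\psi_\go$ to a contracting $C^2$ diffeomorphism of $\bbR$, and extend $g\circ\psi_\go$ to $\bbR^N$, with uniform bounds. Then $\Phi_\go:=\mathrm{id}+\gep\,g\circ\psi_\go$ is a diffeomorphism, and $F=\Phi_\go\circ f$ on the cell $\go$. Set
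\[
\psi^\gep_\go:=\psi_\go\circ\Phi_\go^{-1}\,,\qquad\widetilde X_0:=X_0\,,\qquad\widetilde X_t:=\psi^\gep_{\go_t}(\widetilde X_{t-1})\,.
\]
By contraction $|\widetilde X_t-X_t|\le C\gep$ for all $t$. If $X_{t-1}$ is at distance at least $\sqrt\gep$ from $\partial Q$, then $\widetilde X_t$ lies in the interior of the cell $\go_t$ and $F(\widetilde X_t)=\widetilde X_{t-1}$. In this case we set $D_t:=DF(\widetilde X_t)$, and otherwise $D_t:=DF(X_t)$. The matrix $D_t$ is $\cF_t$-measurable and
\begin{equation}\label{eq:D}
D_t(i,i)=f_i'(X_t)+O(\gep)\,,\qquad D_t(i,j)=\gep\,\partial_jg_i(X_t)+O(\gep^2)\ \text{ if }i\to j\,,
\end{equation}
while its other entries vanish.

Identify $\wedge^m\bbR^N$ with $\bbR^\cS$. Given a measurable field $\mathsf v:Q\to\bbR^\cS$ of unit vectors, we set
\begin{equation}\label{eq:v}
\hat v_t:=\wedge^m\big(D_t^\tr\cdots D_1^\tr\big)\mathsf v(X_0)\,,\qquad v_t(I):=e^{-tm\chi+\beta_I(X_t)}\hat v_t(I)\,,
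\end{equation}
and
\[
n:=\lceil k^4\rceil\,,\qquad\gamma=\gamma(\mathsf v):=\frac1n\bbE\log\|v_n\|\,.
\]

\begin{proposition}\label{th:reduce}
Up to errors $O(1/n)$, the number $\lambda_1+\dots+\lambda_m-m\chi$ lies between $\inf_{\mathsf v}\gamma(\mathsf v)$ and $\sup_{\mathsf v}\gamma(\mathsf v)$.
\end{proposition}

\begin{proof}
Write $\Pi_t(x):=\wedge^mDF^t(x)^\tr$. The average of $\log\|\Pi_t(x)w\|$ over unit vectors $w$ is $\log\|\Pi_t(x)\|+O(1)$. So $\lambda_1+\dots+\lambda_m$ is the limit, as $q\to\infty$, of the average over $w$ of $\frac1{qn}\int\log\|\Pi_{qn}w\|\dd\mu_\gep$. Since $\Pi_{(q+1)n}(x)=\Pi_n(x)\Pi_{qn}(F^nx)$ and $\mu_\gep$ is invariant, telescoping writes this as an average of quantities
\begin{equation}\label{eq:block}
\frac1n\int\log\|\Pi_n(x)\mathsf v(F^nx)\|\,\mu_\gep(\mathrm dx)\,,
\end{equation}
with $\mathsf v$ of the form $\Pi_{qn}w/\|\Pi_{qn}w\|$.

The event that $X_0,\dots,X_{n-1}$ stay at distance at least $\sqrt\gep$ from $\partial Q$ has probability $1-O(n\sqrt\gep)$. On this event $\hat v_n=\Pi_n(\widetilde X_n)\mathsf v(F^n\widetilde X_n)$, and $\widetilde X_n$ determines $(X_0,\go_1,\dots,\go_n)$. The latter has density $h(X_n)|\det\partial X_n/\partial X_0|$, and replacing $X_n$ with $\widetilde X_n$ changes this expression by a factor $1+O(n\gep)$. So the law of $\widetilde X_n$ is within $O(n\sqrt\gep)$ of $\mu$, hence of $\mu_\gep$, in total variation. The logarithm in \eqref{eq:block} is $O(n)$ and $\beta$ is bounded. Therefore \eqref{eq:block} equals $m\chi+\gamma(\mathsf v)+O(1/n)$.
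\end{proof}

All the estimates below are uniform in $\mathsf v$.

\subsection{Logarithmic coordinates and the boundary layer}
We have $v_t=M_tv_{t-1}$, where the matrix $M_t$ satisfies
\begin{equation}\label{eq:M}
|M_t(J,J)|=e^{z_J(t)}(1+O(\gep))\,,\qquad|M_t(J,I)|+|M_t^{-1}(J,I)|\le C\gep^{d(I,J)}\,.
\end{equation}
To see this, expand the minor of $D_t$ with rows $I$ and columns $J$ as a sum over bijections from $I$ to $J$. A bijection that displaces $a$ elements contributes $O(\gep^a)$, and it contributes only if it displaces them along edges. The displaced elements form cycles and open chains. Dropping the cycles and advancing each chain from its front end gives $d(I,J)\le a$. The bound on $M_t^{-1}$ follows from Cramer's rule and the triangle inequality for $d$. The same expansion shows that, if $I\to J$ by replacing $i$ with $j$, then
\begin{equation}\label{eq:minor}
(\wedge^mD_t^\tr)(J,I)\,=\,\pm\gep\,\partial_jg_i(X_t)\prod_{l\in I\cap J}f_l'(X_t)+O(\gep^2)\,,
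\end{equation}
with a sign that depends only on $I$ and $J$.

A coordinate of $v_t$ can be very small because of a cancellation. So instead of $\log|v_t(J)|$ we use its envelope $Y_t(J)$, together with the \emph{slack} $r_t(J)$:
\begin{equation}\label{eq:Yr}
Y_t(J):=\max_I\big\{\log|v_t(I)|-k\,d(I,J)\big\}\,,\qquad r_t(J):=k+\min_{I\ne J}\frac{Y_t(J)-Y_t(I)}{d(I,J)}\,.
\end{equation}
By the triangle inequality $r_t(J)\ge0$. Thus $Y_t$, modulo constants, lives in a polytope of size $k$, and the slacks measure the distance to its boundary. Note also that $Y_t(J)=\log\|v_t\|+O(k)$.

\begin{lemma}\label{th:walk}
The increments of $Y_t(J)$ and $r_t(J)$ are bounded by a constant $c_0$, and
\begin{equation}\label{eq:walk}
Y_{t+1}(J)-Y_t(J)=z_J(t+1)+e_t(J)\quad\text{with}\quad|e_t(J)|\le C\big(e^{-r_t(J)}+\gep\big)\,.
\end{equation}
Moreover, if $r_t(J)>0$ then $|v_t(J)|=e^{Y_t(J)}$ and
\begin{equation}\label{eq:free}
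v_{t+1}(J)=M_{t+1}(J,J)\,v_t(J)\big(1+O(e^{-r_t(J)})\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
The bound on the increments follows from the second part of \eqref{eq:M} and the triangle inequality. If $r_t(J)>0$, the maximum in \eqref{eq:Yr} can only be attained at $I=J$, and $\gep^{d(I,J)}|v_t(I)|\le e^{-r_t(J)}|v_t(J)|$ for $I\ne J$. This gives \eqref{eq:free}. It also gives \eqref{eq:walk} when $r_t(J)$ exceeds a large constant, because then $r_{t+1}(J)>0$ too. Otherwise \eqref{eq:walk} only asserts that $e_t(J)$ is bounded.
\end{proof}

We stress that the sign of $e_t(J)$ is unknown. For a sequence of random variables we write $\langle\varphi\rangle:=\frac1n\sum_{t=0}^{n-1}\bbE\varphi_t$, and for $j=0,1,\dots$ we set
\[
\pi(j)\,:=\,\sum_{J\in\cS}\big\langle\ind_{j\le r(J)<j+1}\big\rangle\,.
\]
Here is the central estimate. It is proven in Section~\ref{sec:layer}.

\begin{proposition}\label{th:layer}
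$\pi(j)\le C/k$ for all integers $0\le j\le k/2$.
\end{proposition}

\subsection{Looking from a face: the edge chain}
Suppose that $I\to J$ by replacing $i$ with $j$, and that $Y$ is close to the face $Y(J)=Y(I)-k$ and to no other. By \eqref{eq:minor}, as $\gep\searrow0$ the ratio $\pm\hat v(J)/(\gep\hat v(I))$ follows the recursion
\begin{equation}\label{eq:edge}
x_t=\psi_{\go_t}(x_{t-1})\,,\qquad\varrho_t=\frac{f_j'(x_t)\varrho_{t-1}+\partial_jg_i(x_t)}{f_i'(x_t)}\,,
\end{equation}
written for the limit maps. This is the counterpart of the reduced chain of \cite{GG}.

\begin{lemma}\label{th:edge}
For every edge $i\to j$, every $(x_0,\varrho_0)\in Q\times\bbR$ and every $a>0$, some finite sequence of branches leads to $|\varrho_t|>a$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of the points of $Q\times[-a,a]$ from which $|\varrho_t|\le a$ for all $t$ and all branches, and suppose that it is not empty. It is compact and invariant under \eqref{eq:edge}. Its projection on $Q$ is closed and invariant under every $\psi_\go$, so it is the whole of $Q$.

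The difference between two solutions with the same $x_0$ is multiplied by $\prod_tf_j'(x_t)/f_i'(x_t)$, which is unbounded along suitable branches by Lemma~\ref{th:steer}. Hence $\mathcal K$ has exactly one point above each $x$. Being compact, it is the graph of a continuous function $u$. The invariance of this graph is \eqref{eq:remov}, which contradicts (H2).
\end{proof}

\section{The glued test functions, the one step bounds and the proofs of Theorems \ref{th:two} and \ref{th:main}}\label{sec:onestep}

\subsection{Two maps}
\begin{proof}[Proof of Theorem~\ref{th:two}]
Here $m=1$ and $y_t:=Y_t(1)-Y_t(2)\in[-k,k]$, with $r_t(1)=k+y_t$ and $r_t(2)=k-y_t$. Set $\vartheta^2:=\gs_1^2+\gs_2^2$ and $\alpha:=2\Delta/\vartheta^2=O(1/k)$. Define $\phi$ by $\phi(0)=0$ and
\[
\phi'(y)=\frac{1-e^{-\alpha(y+k)}}{1-e^{-2\alpha k}}\,,
\]
which is read as $(y+k)/(2k)$ if $\alpha=0$. Then $\phi'(-k)=0$, $\phi'(k)=1$, $\phi''=O(k^{-1})$ and $\phi'''=O(k^{-2})$ on $[-k,k]$, and
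\begin{equation}\label{eq:ode}
\Delta\Big(\phi'-\frac12\Big)+\frac{\vartheta^2}2\phi''\,=\,\frac\Delta2\coth(\alpha k)\,=:\,\Gamma\,.
\end{equation}
The test function is $\Psi_t:=Y_t(2)+\phi(y_t)=\log\|v_t\|+O(k)$. Omitting time indices, Taylor's formula and \eqref{eq:walk} give
\[
\Psi_{t+1}-\Psi_t=\phi'\,(z_1+e(1))+(1-\phi')(z_2+e(2))+\frac{\phi''}2\big(z_1-z_2+e(1)-e(2)\big)^2+O(k^{-2})\,.
\]
By the boundary conditions, $\phi'\le Cr(1)/k$ and $1-\phi'\le Cr(2)/k$. So the terms that contain $e$ are bounded by $Ck^{-1}\sum_J(1+r_t(J))e^{-r_t(J)}+C\gep$. Their average is $O(k^{-2})$ by Proposition~\ref{th:layer}. Using \eqref{eq:moments} and \eqref{eq:ode} for the other terms, we get
\[
\gamma\,=\,\Gamma+\frac12\big\langle\phi''(y)\,\big(s_1(X)+s_2(X)-\vartheta^2\big)\big\rangle+O(k^{-2})\,.
\]
By \eqref{eq:gap}, $s_1+s_2-\vartheta^2=\zeta-P\zeta$ with $\zeta$ bounded. The remaining average is thus the average of $\phi''(y_t)(\zeta(X_t)-\zeta(X_{t+1}))$, which is $O(k^{-2})$ by summation by parts. Proposition~\ref{th:reduce} gives the result for $\lambda_1$, and \eqref{eq:sum} gives it for $\lambda_2$.
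\end{proof}

\subsection{The general case: upper bound}
Fix $T>0$, set $R_*:=3\log k$, and cut time into blocks of length $b:=\lfloor Tk^2\rfloor$. For a given block let $\mathsf L$ be defined like $L_T$ in \eqref{eq:LT}, with three changes: the times are integers in the block, $B_I$ is replaced by the partial sums of $z_I$, and each move costs $k-R_*$. The law of $\mathsf L$ is the same for all blocks.

\begin{lemma}\label{th:CLT}
$\bbE\mathsf L/k\to\bbE L_T<\infty$. The number $K$ of moves of an optimal strategy for $\mathsf L$ satisfies $\bbE K^2\le C_T$.
\end{lemma}

\begin{proof}
Cut the block each time one of the partial sums of the $z_I$ has moved by $k/10$ since the previous cut, and let $q$ be the number of pieces. By Doob's inequality each piece but the last lasts at least $ck^2$ steps with conditional probability at least $1/2$. So $q$ has exponential tails, uniformly in $k$. On each piece the partial sums oscillate by at most $k/4$. A strategy with $K$ moves therefore has value at most $(K+q)k/4-Kk/2$, while the strategy with no move has value at least $-qk/4$. Hence optimal strategies have $K\le2q$, and $|\mathsf L|\le qk/4$. The same argument applies to $L_T$.

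By \eqref{eq:gap}, \eqref{eq:moments} and the martingale invariance principle \cite[Th.~7.1.4]{EK}, the partial sums of $(z_i)$, with time divided by $k^2$ and space by $k$, converge in law to $(B_i)$. We may assume that the convergence is almost sure and uniform. Then $q$ stays bounded, and the supremum over strategies with a bounded number of moves passes to the limit. So $\mathsf L/k\to L_T$, and the bound on $q$ provides uniform integrability.
\end{proof}

By \eqref{eq:M}, $|M_t(J,I)|$ is at most $\exp(z_J(t)-(k-R_*)d(I,J))$ multiplied by $1+C\gep$ if $I=J$, and by $Ck^{-3}$ otherwise. Expand the product of the $M_t$ over a block as a sum over paths in $\cS$, and connect both ends of each path to $J_0$. We find that the norm of this product is at most $C(1+Ck^{-3})^b\exp(\mathsf L+2d_*k)$. The last, incomplete block contributes $O(b/n)$ to $\gamma$. By Lemma~\ref{th:CLT}, $\limsup k\gamma\le(\bbE L_T+2d_*)/T$, and letting $T\to\infty$
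\begin{equation}\label{eq:upper}
\limsup_{\gep\searrow0}\,\sup_{\mathsf v}\,k\gamma(\mathsf v)\,\le\,A_m\,.
\end{equation}

\subsection{The general case: lower bound}
For $0\le R\le k$ we use the test functions
\begin{equation}\label{eq:W}
W^R_t(J)\,:=\,\max_I\big\{Y_t(I)-(k-R)\,d(I,J)\big\}\,=\,\log\|v_t\|+O(k)\,.
\end{equation}
Away from the boundary $W^R(J)$ equals $Y(J)$. Near the boundary it follows another coordinate, one on which the coupling hardly acts. Let $I_t=I_t^R(J)$ be an $\cF_t$-measurable maximizer in \eqref{eq:W}, equal to $J$ whenever possible.

\begin{lemma}\label{th:onestep}
Every maximizer $I$ in \eqref{eq:W} satisfies $r_t(I)\ge R$, and $I_t=J$ if and only if $r_t(J)\ge R$. Moreover
\begin{equation}\label{eq:onestep}
W^R_{t+1}(J)-W^R_t(J)\,=\,z_{I_t}(t+1)+e_t(I_t)+G^R_t(J)\,,\qquad0\le G^R_t(J)\le2c_0\,,
\end{equation}
and $G_t^R(J)\ge r_{t+1}(J)-R$ whenever $r_t(J)<R\le r_{t+1}(J)$.
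\end{lemma}

\begin{proof}
If $I$ is a maximizer, then for every $I'$
\[
Y_t(I')-Y_t(I)\,\le\,(k-R)\big(d(I',J)-d(I,J)\big)\,\le\,(k-R)\,d(I',I)\,,
\]
which means that $r_t(I)\ge R$. Conversely, $r_t(J)\ge R$ says exactly that $J$ is a maximizer. The identity \eqref{eq:onestep} holds with
\[
G^R_t(J):=W^R_{t+1}(J)-Y_{t+1}(I_t)+(k-R)\,d(I_t,J)\,,
\]
and this quantity lies in $[0,2c_0]$. Finally, if $r_t(J)<R$ then $I_t\ne J$, and $W^R_{t+1}(J)\ge Y_{t+1}(J)$ gives $G_t^R(J)\ge(r_{t+1}(J)-R)\,d(I_t,J)$.
\end{proof}

One can read \eqref{eq:onestep} as a discrete Tanaka formula, in which $G^R$ is the local time at level $R$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $R=R_*$ and consider a block $[t_0,t_0+b]$. Set
\[
H\,:=\,\max_J\,\max_{t_0\le t\le t_0+b}\,\Big|\sum_{s=t_0}^{t-1}\big(z_{I_s^R(J)}(s+1)-z_J(s+1)\big)\Big|\,.
\]
By Lemma~\ref{th:onestep} and \eqref{eq:walk}, for $t<t'$ in the block
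\[
W^R_{t'}(J)-W^R_t(J)\,\ge\,\sum_{s=t+1}^{t'}z_J(s)-2H-Ck^{-3}(t'-t)\,.
\]
Moreover $W^R_t(J)\ge W^R_t(I)-(k-R)$ if $I\to J$. Following an optimal strategy for $\mathsf L$, we obtain
\begin{equation}\label{eq:lower}
W^R_{t_0+b}(J_0)-W^R_{t_0}(J_0)\,\ge\,\mathsf L-2(K+1)H-Cbk^{-3}\,.
\end{equation}

Let $\tau\le b$ be the number of times $s\in[t_0,t_0+b)$ at which $\min_Jr_s(J)<R$. Only these times contribute to $H$. By \eqref{eq:moments} and Doob's inequality,
\[
\bbE H^2\,\le\,C\,\bbE\tau+Ck^{-2}\,\bbE\tau^2\,\le\,C_T\,\bbE\tau\,.
\]
By Proposition~\ref{th:layer} the mean of $\bbE\tau$ over the complete blocks in $[0,n]$ is at most $CbR/k\le C_Tk\log k$. By Lemma~\ref{th:CLT} and the Cauchy--Schwarz inequality, the mean of $\bbE[(K+1)H]$ is then $O(\sqrt{k\log k})=o(k)$. Summing \eqref{eq:lower} over the blocks yields $\liminf\inf_{\mathsf v}k\gamma(\mathsf v)\ge\bbE L_T/T$. We let $T\to\infty$ and conclude by \eqref{eq:upper} and Proposition~\ref{th:reduce}.
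\end{proof}

\section{Boundary layer estimate: the proof of Proposition~\ref{th:layer}}\label{sec:layer}

From Section~\ref{sec:onestep} we use only \eqref{eq:upper} and Lemma~\ref{th:onestep}, which do not rely on Proposition~\ref{th:layer}. We first bound the local times. This controls all the levels above a large constant $R_0$. The levels below $R_0$ are then handled with the edge chain.

\medskip\noindent\emph{Step 1: the local times are small.}
Average \eqref{eq:onestep} over time. The left-hand side gives $\gamma+O(k/n)$, which is at most $C/k$ by \eqref{eq:upper}. The term $z_{I_t}(t+1)$ gives $O(1/k)$ by \eqref{eq:moments}. Since $r_t(I_t)\ge R$, \eqref{eq:walk} yields
\begin{equation}\label{eq:loctime}
\langle G^R(J)\rangle\,\le\,\frac Ck+C\sum_{i\ge\lfloor R\rfloor}e^{-i}\pi(i)\qquad\text{for }0\le R\le k\,.
\end{equation}

\medskip\noindent\emph{Step 2: the levels above $R_0$.}
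Take $\ell$ from Lemma~\ref{th:steer} with $a=d_*+1$. Suppose that $r_t(J)\in[j,j+1)$, where $R_0\le j\le k/2$, and that the next $\ell$ branches are those given by that lemma. We claim that, if the integer $R_0$ is large,
\begin{equation}\label{eq:up}
r_{t+\ell}(J)\,\ge\,j+2\,.
\end{equation}

Let $I$ attain the minimum that defines $r_{t+\ell}(J)$. Then $I$ is a maximizer in \eqref{eq:W} at time $t+\ell$ for $R=r_{t+\ell}(J)\le k$. So $r_{t+\ell}(I)\ge r_{t+\ell}(J)$ by Lemma~\ref{th:onestep}. Consequently the slacks of both $I$ and $J$ are at least $R_0-2c_0\ell$ during $[t,t+\ell]$, and for large $R_0$ their errors in \eqref{eq:walk} add up to at most $2$. On the other hand, the sum of $z_J-z_I$ over these steps is at least $2d_*+2$. So $Y(J)-Y(I)$ increases by at least $2d_*$, which proves \eqref{eq:up}.

On this event the slack of $J$ crosses $[j+1,j+2]$ upward within $\ell$ steps. One of these steps crosses a subinterval of length at least $1/\ell$, and by Lemma~\ref{th:onestep}
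\[
\sum_{s=t}^{t+\ell-1}\int_{j+1}^{j+2}G_s^R(J)\dd R\,\ge\,\frac1{2\ell^2}\,.
\]
The event has conditional probability at least $p_0^\ell$. We average over $t$, noting that a bounded shift of time changes the average of a bounded sequence by $O(1/n)$. With \eqref{eq:loctime} we get
\[
\pi(j)\,\le\,\frac Ck+C\sum_{i>j}e^{-i}\pi(i)\qquad\text{for }R_0\le j\le k/2\,,
\]
where $C$ does not depend on $R_0$. Since $\sum_i\pi(i)=|\cS|$, the terms with $i>k/2$ contribute $O(e^{-k/2})$. If $R_0$ is large, the other terms contribute at most half of $\max_{R_0\le i\le k/2}\pi(i)$. We fix such an $R_0$ and conclude that
\begin{equation}\label{eq:middle}
\pi(j)\le C/k\qquad\text{for }R_0\le j\le k/2\,.
\end{equation}

\medskip\noindent\emph{Step 3: the levels below $R_0$.}
It remains to exclude that the process sticks to the boundary.

\begin{lemma}\label{th:escape}
There is $\ell_1$ such that the following holds for small $\gep$. Whenever $\min_Jr_t(J)<R_0$, some sequence of at most $\ell_1$ further branches, possibly empty, leads to a state in which one of the slacks belongs to $[R_0,\ell_1]$.
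\end{lemma}

By this lemma and \eqref{eq:middle},
\[
\big\langle\ind_{\min_Jr(J)<R_0}\big\rangle\,\le\,p_0^{-\ell_1}(\ell_1+1)\sum_{j=R_0}^{\ell_1}\pi(j)+O(1/n)\,\le\,\frac Ck\,,
\]
and Proposition~\ref{th:layer} follows.\qed

\begin{proof}[Proof of Lemma~\ref{th:escape}]
Suppose not. Then for every integer $q$ there are $\gep_q\le1/q$ and a state with $\min_Jr(J)<R_0$ from which no sequence of at most $q$ branches produces a slack in $[R_0,q]$. We call time $0$ the time of this state. The slacks have bounded increments. So for large $q$ the nonempty set $\cU:=\{J:r(J)<R_0\}$ does not change along these sequences, and the slacks outside $\cU$ stay above $q$.

Let $J$ maximize $Y_0$ over $\cU$. Passing to a subsequence, we may assume that $\cU$ and $J$ do not depend on $q$, that $X_0$ converges to some $x_0$, and that for each $I\ne J$ the number
\[
Y_0(J)-Y_0(I)+k\,d(I,J)
\]
converges in $[0,\infty]$. Let $\cI$ be the set of those $I\neq J$ for which the limit is finite. It is not empty, because $J\in\cU$.

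We claim that every $I\in\cI$ satisfies $I\notin\cU$ and $I\to J$. The first property holds because $Y_0(I)\ge Y_0(J)+k-O(1)$. For the second, suppose that $d(I,J)\ge2$ and let $I\to I'$ be the first move of a shortest path to $J$. The nonnegative numbers $Y_0(I')-Y_0(I)+k$ and $Y_0(J)-Y_0(I')+k\,d(I',J)$ have a bounded sum. The bound on the first one gives $I'\in\cU$. The bound on the second one gives $Y_0(I')>Y_0(J)$. This contradicts the choice of $J$.

We now pass to the limit. Let $\hat v_s(I):=e^{sm\chi-\beta_I(X_s)}v_s(I)$, which evolves by the matrices $\wedge^mD_s^\tr$, and set
\[
w_s(J):=\lim_qe^{-Y_0(J)}\hat v_s(J)\,,\qquad w_s(I):=\lim_q\gep_q\,e^{-Y_0(J)}\hat v_s(I)\quad\text{for }I\in\cI\,.
\]
For $s=0$ these limits exist along a subsequence, and $w_0(I)\ne0$ for $I\in\cI$ because $|v_0(I)|=e^{Y_0(I)}$. Fix any finite sequence of branches. The coordinates in $\cI$ obey \eqref{eq:free} with an error $O(e^{-q})$. By \eqref{eq:M}, the coordinates outside $\cI\cup\{J\}$ contribute $o(e^{Y_0(J)})$ to $v_s(J)$. By \eqref{eq:D} and \eqref{eq:minor} the limits therefore exist for all $s$, and
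\begin{equation}\label{eq:limit}
\begin{split}
w_s(I)&=a_I(x_s)\,w_{s-1}(I)\qquad\text{for }I\in\cI\,,\\
w_s(J)&=a_J(x_s)\,w_{s-1}(J)+\sum_{I\in\cI}b_I(x_s)\,w_{s-1}(I)\,.
\end{split}
\end{equation}
Here $a_I:=\prod_{l\in I}f_l'$, and $b_I:=\pm a_{I\cap J}\,\partial_jg_i$ if $J$ is obtained from $I$ by replacing $i$ with $j$. Furthermore $r_s(J)<R_0$, and for large $q$ the minimum that defines $r_s(J)$ is attained in $\cI$. Hence
\begin{equation}\label{eq:stuck}
|w_s(J)|\,\le\,C\max_{I\in\cI}|w_s(I)|\,,
\end{equation}
with the same $C$ for all $s$ and all sequences of branches.

Finally we isolate one face. Fix $I\in\cI$. By Lemma~\ref{th:steer} there is an infinite sequence of branches along which $w_s(I')/w_s(I)\to0$ for every other $I'\in\cI$. By \eqref{eq:stuck}, $(x_s,\pm w_s(J)/w_s(I))$ has a limit point $(x^*,\varrho^*)$, where the sign is the one in $b_I$. Append an arbitrary finite sequence of branches to the first $s$ ones, and let $s\to\infty$ along the corresponding subsequence in \eqref{eq:limit} and \eqref{eq:stuck}. We find that the edge chain \eqref{eq:edge} started from $(x^*,\varrho^*)$ satisfies $|\varrho_t|\le C$ for every choice of branches. This contradicts Lemma~\ref{th:edge}.
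\end{proof}

\section{The one-way ring: the proof of Theorem~\ref{th:ring}}\label{sec:ring}

By Theorem~\ref{th:two} and Brownian scaling we may assume that $N\ge3$ and $\gs=1$. We label the cycle so that its edges are $i+1\to i$, with indices modulo $N$. We will compute $A_m$ from a diffusion that has an explicit invariant measure. For $m=1$ this diffusion is the periodic version of the polymer of O'Connell and Yor \cite{OY}. The link between such polymers and the potentials of mirror symmetry goes back to \cite{OC}.

\subsection{An explicit invariant measure}
Let $\mathrm{Gr}_+$ be the set of the $m$-planes of $\bbR^N$ whose Pl\"ucker coordinates $(p_J)_{J\in\cS}$, defined up to a common factor, are all positive. In this section we write
\[
J_i:=\{i-m+1,\dots,i\}\,,\quad J_i^+:=(J_i\setminus\{i\})\cup\{i+1\}\,,\quad V_i:=\frac{p_{J_i^+}}{p_{J_i}}\,,\quad V:=\sum_{i=1}^NV_i\,.
\]
Let $\Omega:=\mathrm dx/\prod_ip_{J_i}$, where $\mathrm dx$ is the Lebesgue measure in the affine chart $p_{J_m}=1$.

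We use the following known description of $V$ and $\Omega$ (\cite{MR}, see also \cite{RW}). For $0\le a\le m$ and $0\le b\le N-m$, let $p_{a,b}$ be the coordinate of $\{1,\dots,m-a\}\cup\{m-a+b+1,\dots,m+b\}$. For $a,b\ge1$ set $y_{a,b}:=\log(p_{a,b}/p_{a-1,b-1})$. Then $y$ is a diffeomorphism from $\mathrm{Gr}_+$ onto $\bbR^{m(N-m)}$, it sends $\Omega$ to the Lebesgue measure, and
\begin{equation}\label{eq:mirror}
V\,=\,e^{y_{1,1}}+\sum_{a<m,\ b}e^{y_{a+1,b}-y_{a,b}}+\sum_{a,\ b<N-m}e^{y_{a,b+1}-y_{a,b}}+e^{-y_{m,N-m}}\,.
\end{equation}
The exponents met along a monotone path from $(1,1)$ to $(m,N-m)$, including the first and the last one in \eqref{eq:mirror}, add up to zero. So all the exponents are nonpositive only if $y=0$, and by homogeneity the largest one is at least $c|y|$. By dominated convergence
\[
\mathcal Z(k):=\int e^{-\gep V}\dd\Omega\ \stackrel{k\to\infty}{\sim}\ \mathrm{const}\cdot k^{m(N-m)}\,.
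\]
The function $\gep V=e^{-k}V$ is convex in $(k,y)$, so $\log\mathcal Z$ is concave by Pr\'ekopa's theorem. We may therefore differentiate this asymptotic relation. With $\nu:=e^{-\gep V}\Omega/\mathcal Z$, we get
\begin{equation}\label{eq:dim}
\nu(\gep V)\,=\,(\log\mathcal Z)'(k)\,\sim\,\frac{m(N-m)}k\,.
\end{equation}

Consider the Stratonovich equation $\mathrm dv_i=v_i\circ\mathrm dB_i+\gep\,\varsigma_iv_{i+1}\dd t$ in $\bbR^N$, where $\varsigma_N:=(-1)^{m-1}$ and $\varsigma_i:=1$ otherwise. It acts on the Pl\"ucker coordinates by
\begin{equation}\label{eq:SDE}
\mathrm dp_J\,=\,p_J\circ\mathrm dB_J+\gep\sum_{I\to J}p_I\dd t\,.
\end{equation}
So it defines a non exploding diffusion on $\mathrm{Gr}_+$. Its generator is $\mathcal A=\frac12\sum_l\partial_l^2+\gep\mathsf X$, where the vector field $\partial_l$ generates the dilations of $v_l$, and $\mathsf Xp_J=\sum_{I\to J}p_I$.

\begin{lemma}\label{th:inv}
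The probability $\nu$ is invariant for this diffusion.
\end{lemma}

\begin{proof}
A matrix $\mathsf M$ that sends $p$ to $p'$ acts on the affine chart with Jacobian $|\det\mathsf M|^m(p_{J_m}/p'_{J_m})^N$. Its Jacobian with respect to $\Omega$ is thus $|\det\mathsf M|^m\prod_ip_{J_i}/p'_{J_i}$. Each index belongs to $m$ of the sets $J_i$, so $\partial_l$ has divergence zero. Since $\mathsf X$ comes from a traceless matrix and $\mathsf Xp_{J_i}=p_{J_i^+}$, the divergence of $\mathsf X$ is $-V$.

We have $\partial_lV=V_{l-1}-V_l$ and $\sum_l\partial_l^2V=2V$. Moreover
\[
\mathsf XV_i=-V_i^2+\frac{p_{J_i'}+p_{J_i''}}{p_{J_i}}\,,
\]
where $J_i':=(J_i\setminus\{i\})\cup\{i+2\}$ and $J_i'':=(J_i\setminus\{i-1\})\cup\{i+1\}$. The term with $J_i'$ is absent if $m=N-1$, and the term with $J_i''$ is absent if $m=1$. The three term Pl\"ucker relation reads
\[
V_iV_{i+1}=\frac{p_{J_i'}}{p_{J_i}}+\frac{p_{J_{i+1}''}}{p_{J_{i+1}}}\,,
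\]
and in the two extreme cases this identity is immediate. Summing over $i$ gives $\mathsf XV=-\frac12\sum_l(V_l-V_{l-1})^2$. The adjoint of $\mathcal A$ with respect to $\Omega$ therefore satisfies
\[
e^{\gep V}\mathcal A^*e^{-\gep V}\,=\,-\gep V+\frac{\gep^2}2\sum_l(V_l-V_{l-1})^2+\gep^2\,\mathsf XV+\gep V\,=\,0\,.
\]
Thus $\nu(\mathcal A\varphi)=0$ for all $\varphi\in C_c^\infty(\mathrm{Gr}_+)$. For a non exploding diffusion with smooth coefficients this implies invariance, by Echeverr\'ia's theorem \cite[Th.~4.9.17]{EK}.
\end{proof}

\subsection{Back to the switching problem}
Start \eqref{eq:SDE} from $\nu$, fix $i$, and use $J:=J_i$ as the base point in \eqref{eq:LT}. We have $\mathrm d\log p_J=\mathrm dB_J+\gep V_i\dd t$. So $t^{-1}\log(p_J(t)/p_J(0))$ has mean $\nu(\gep V_i)$, and by the ergodic theorem it converges almost surely and in $L^1$. On the other hand $p_J(t)=\sum_IZ_t(J,I)p_I(0)$, where
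\[
Z_t(J,I)=\sum_{K\ge0}\gep^K\sum_{I=I_0\to\dots\to I_K=J}\ \int_{0<t_1<\dots<t_K<t}e^{\sum_{a=0}^K(B_{I_a}(t_{a+1})-B_{I_a}(t_a))}\dd t_1\cdots\mathrm dt_K\,,
\]
with $t_0=0$ and $t_{K+1}=t$.

For an upper bound fix $\eta\in(0,1)$, and let $L_t^\kappa$ be the value of \eqref{eq:LT} when each move costs $\kappa:=(1-\eta)k$. There are at most $N^K$ sequences of $K$ moves, so
\[
\log Z_t(J,I)\,\le\,N\gep^\eta t+L^\kappa_t+\kappa d_*\,.
\]
By Brownian scaling and the subadditive ergodic theorem, $L_t^\kappa/t\to A_m/\kappa$ almost surely. Hence $\nu(\gep V_i)\le N\gep^\eta+A_m/\kappa$.

For a lower bound we use $\nu(\gep V_i)\ge t^{-1}\bbE\log Z_t(J,J)$ with $t=Tk^2$. By Brownian scaling, $Z_t(J,J)$ has the law of a sum of integrals over the strategies on $[0,T]$, with integrand $k^{2K}\exp(k\cdot\text{value of the strategy})$. In this representation $k^{-1}\log Z_t(J,J)$ is at least $B_J(T)$, and by continuity of the paths its lower limit is at least $L_T$. Fatou's lemma gives $\liminf k\,\nu(\gep V_i)\ge\bbE L_T/T$.

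Letting $\eta\searrow0$ and $T\to\infty$, we obtain $k\,\nu(\gep V_i)\to A_m$ for every $i$. Summing over $i$ and comparing with \eqref{eq:dim} gives $NA_m=m(N-m)$. The formula for $\lambda_j$ follows from Theorem~\ref{th:main}.\qed

\appendix

\section{The invariant measure of the coupled system}

\begin{proof}[Proof of Lemma~\ref{th:acip}]
Let $\cL$ and $\cL_0$ be the transfer operators of $F$ and $f$ with respect to the Lebesgue measure. Let $\|\cdot\|_{\mathrm{BV}}$ be the bounded variation norm, on $\bbR^N$ in case (a) and on the torus in case (b). We first show that for each fixed $\ell$ and small $\gep$
\begin{equation}\label{eq:LY}
\|\cL^\ell\varphi\|_{\mathrm{BV}}\,\le\,(1+4\sqrt N)\,\theta_0^\ell\,\|\varphi\|_{\mathrm{BV}}+C_\ell\|\varphi\|_1\,,
\end{equation}
where $\theta_0<1$ is a common Lipschitz constant of the $\psi_\go^\gep$. By approximation we may take $\varphi$ smooth. In case (b) it suffices to differentiate $\cL^\ell\varphi$.

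In case (a), $\cL^\ell\varphi$ is the sum over $(\go_1,\dots,\go_\ell)$ of $\ind_U\cdot(\varphi\circ\Psi)\,|\det D\Psi|$, where $\Psi:=\psi^\gep_{\go_\ell}\circ\dots\circ\psi^\gep_{\go_1}$ and
\[
U:=\big\{y:\ \Phi_{\go_s}^{-1}\circ\psi^\gep_{\go_{s-1}}\circ\dots\circ\psi^\gep_{\go_1}(y)\in Q\ \text{ for }s=1,\dots,\ell\big\}\,.
\]
Without coupling, each of these conditions confines $y$ to a box that contains $Q$, and the first box is $Q$ itself. The coupling moves the faces of the boxes by $O(\gep)$ in $C^1$. So $U$ is a Lipschitz domain whose outer normal $\mathbf n$ satisfies $(y-y_0)\cdot\mathbf n\ge1/4$, where $y_0$ is the center of $Q$. The divergence theorem applied to $|\xi|\,(y-y_0)$ gives
\[
\int_{\partial U}|\xi|\,\le\,4\int_U\big(\sqrt N\,|\nabla\xi|+N|\xi|\big)\,.
\]
We apply this to $\xi=(\varphi\circ\Psi)|\det D\Psi|$, change variables and sum. Since the sets $\Psi(U)$ have disjoint interiors, we get \eqref{eq:LY}.

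Use \eqref{eq:LY} with $\ell=1$ and with a large $\ell$, and recall that BV is dense and compactly embedded in $L^1$. It follows that for every probability density $\varphi$ the Ces\`aro averages of $\cL^t\varphi$ have limit points in $L^1$, and that these are invariant densities of BV norm at most $C$. In particular, every invariant density $h_\gep$ obeys this bound.

Since $F=\Phi_\go\circ f$ on each cell and $\Phi_\go$ is $O(\gep)$-close to the identity in $C^1$, we have $\|(\cL-\cL_0)h_\gep\|_1\le C\gep$. Mollifying $h_\gep$ and using \eqref{eq:gap} gives $\|\cL_0^th_\gep-h\|_1\le Ce^{-ct}$. Therefore
\[
\|h_\gep-h\|_1\,\le\,\|\cL_0^th_\gep-h\|_1+\sum_{s<t}\|\cL_0^s(\cL-\cL_0)h_\gep\|_1\,\le\,Ce^{-ct}+Ct\gep\,,
\]
which is $O(k\gep)$ for $t=\lceil k/c\rceil$. So no two invariant densities are mutually singular, which gives uniqueness and ergodicity.

Finally, the set of points whose exponents do not exist or differ from those of $\mu_\gep$ is invariant, and it is $\mu_\gep$-null by Oseledets' theorem. If it had positive Lebesgue measure, the Ces\`aro averages of its indicator would produce an invariant density carried by it. This contradicts uniqueness.
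\end{proof}

\begin{thebibliography}{99}

\bibitem{AZP} V.~Ahlers, R.~Zillmer and A.~Pikovsky, \emph{Lyapunov exponents in disordered chaotic systems: avoided crossing and level statistics}, Phys. Rev. E \textbf{63} (2001), 036213.

\bibitem{CP} F.~Cecconi and A.~Politi, \emph{Analytic estimate of the maximum Lyapunov exponent in coupled-map lattices}, arXiv:chao-dyn/9901014.

\bibitem{Co} O.~Collin, \emph{On the large interaction asymptotics of the free energy density of the Ising chain with disordered centered external field}, arXiv:2403.19626.

\bibitem{CGGH} O.~Collin, G.~Giacomin, R.~L.~Greenblatt and Y.~Hu, \emph{On the Lyapunov exponent for the random field Ising transfer matrix, in the critical case}, arXiv:2501.08797.

\bibitem{CGH} O.~Collin, G.~Giacomin and Y.~Hu, \emph{The random field Ising chain domain-wall structure in the large interaction limit}, arXiv:2401.03927.

\bibitem{Da1} H.~Daido, \emph{Coupling sensitivity of chaos}, Prog. Theor. Phys. \textbf{72} (1984), 853--856.

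\bibitem{Da2} H.~Daido, \emph{Coupling sensitivity of chaos: theory and further numerical evidence}, Phys. Lett. A \textbf{121} (1987), 60--66.

\bibitem{DSS} J.~De Moor, C.~Sadel and H.~Schulz-Baldes, \emph{Scaling of the Lyapunov exponent at a balanced hyperbolic critical point}, arXiv:2411.11063.

\bibitem{DH} B.~Derrida and H.~J.~Hilhorst, \emph{Singular behaviour of certain infinite products of random $2\times2$ matrices}, J. Phys. A \textbf{16} (1983), 2641--2654.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{GG} G.~Giacomin and R.~L.~Greenblatt, \emph{Lyapunov exponent for products of random Ising transfer matrices: the balanced disorder case}, ALEA \textbf{19} (2022), 701--728.

\bibitem{Ke} G.~Keller, \emph{Stochastic stability in some chaotic dynamical systems}, Monatsh. Math. \textbf{94} (1982), 313--333.

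\bibitem{KK} G.~Keller and M.~K\"unzle, \emph{Transfer operators for coupled map lattices}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 297--318.

\bibitem{KKM} A.~Korepanov, Z.~Kosloff and I.~Melbourne, \emph{Explicit coupling argument for non-uniformly hyperbolic transformations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{149} (2019), 101--130.

\bibitem{LPR} R.~Livi, A.~Politi and S.~Ruffo, \emph{Scaling law for the maximal Lyapunov exponent}, J. Phys. A \textbf{25} (1992), 4813--4826.

\bibitem{MR} B.~R.~Marsh and K.~Rietsch, \emph{The B-model connection and mirror symmetry for Grassmannians}, Adv. Math. \textbf{366} (2020), 107027.

\bibitem{OC} N.~O'Connell, \emph{Directed polymers and the quantum Toda lattice}, Ann. Probab. \textbf{40} (2012), 437--458.

\bibitem{OY} N.~O'Connell and M.~Yor, \emph{Brownian analogues of Burke's theorem}, Stochastic Process. Appl. \textbf{96} (2001), 285--304.

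\bibitem{PP} A.~Pikovsky and A.~Politi, \emph{Lyapunov Exponents: A Tool to Explore Complex Dynamics}, Cambridge University Press, 2016.

\bibitem{RW} K.~Rietsch and L.~Williams, \emph{Newton--Okounkov bodies, cluster duality, and mirror symmetry for Grassmannians}, Duke Math. J. \textbf{168} (2019), 3437--3527.

\bibitem{ST} D.~Steinsaltz and S.~Tuljapurkar, \emph{Stochastic growth rates for life histories with rare migration or diapause}, preprint, 2015.

\bibitem{ZAP} R.~Zillmer, V.~Ahlers and A.~Pikovsky, \emph{Scaling of Lyapunov exponents of coupled chaotic systems}, Phys. Rev. E \textbf{61} (2000), 332--341.

\end{thebibliography}

\end{document}
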